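\documentclass[10pt,reqno,oneside]{amsart}
\usepackage[body={145mm,215mm}]{geometry}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{trm}{Theorem}[section]
\newtheorem{lem}[trm]{Lemma}
\newtheorem{prop}[trm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[trm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\CC}{\mathcal C}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\step}[1]{\par\medskip\noindent\underline{#1:}}

\begin{document}

\title[Loss of asymptotic stability for a semilinear damped wave equation]{Loss of asymptotic stability for a semilinear wave equation with linear damping}
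\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A nonzero viscous damping, however localized, drives every finite-energy solution of the linear Klein--Gordon equation on a closed connected manifold to rest. We show that this fails for semilinear equations, in every dimension $d\ge2$. In our example the nonlinearity is smooth and globally Lipschitz, the energy is uniformly convex, the linearization is asymptotically stable, and all solutions tend to zero weakly. Nevertheless, there are initial data, arbitrarily small in $C^\infty$, whose solutions retain almost all of their energy forever. Their trajectories are not precompact, because the energy moves to infinite frequency through a chain of third-harmonic resonances. The example is sharp in the following sense. Its nonlinearity is dominated by every power $\alpha<1$ of the damping coefficient, whereas domination with $\alpha=1$ implies global asymptotic stability. Energy is also retained by a purely cubic equation on $S^2\times S^1$.
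\end{abstract}

\maketitle

\section{Introduction}

We consider a membrane on a nonlinear elastic foundation. It occupies a closed Riemannian manifold $M$, and its deflection $u(t,x)$ under a distributed force $\sqrt{\gamma(x)}\,w(t,x)$ obeys
\[
u_{tt}-\Delta u+V(x)u+f(x,u)=\sqrt\gamma\,w .
\]
The function $\gamma\ge0$ describes where the actuator acts. With the collocated output $\sqrt\gamma\,u_t$ this plant is lossless. The simplest strictly passive feedback is $w=-\sqrt\gamma\,u_t$, and it gives the closed-loop system
\begin{equation}\label{wave}
u_{tt}+\gamma(x)u_t-\Delta u+V(x)u+f(x,u)=0 .
\end{equation}
Suppose that the energy is uniformly convex, and that the zero state is the only motion which dissipates nothing. In finite dimensions, LaSalle's principle would now give asymptotic stability. We ask whether this conclusion holds for \eqref{wave}.

The difficulty is the precompactness of the trajectories. Mileti\'c, St\"urzer, Arnold and Kugi \cite{MSAK} proved it for the classical solutions of a linear Euler--Bernoulli beam with tip mass and a nonlinear passive controller. They regard the linear PDE as a first stage of a nonlinear theory, and they observe that the general compactness criteria are of no help when the linear part is not exponentially stable. Linear plants with nonlinear feedback have since been studied in, e.g., \cite{RZG,HP,PS}. Equation \eqref{wave} is the basic test case for the next stage, in which the plant itself is nonlinear.

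For $f=0$ all solutions of \eqref{wave} tend to zero as soon as $\gamma\not\equiv0$, see \cite{DS,Har85}, and smooth solutions do so at least at a logarithmic rate \cite{Leb}. If every geodesic meets $\{\gamma>0\}$, the linear decay is exponential \cite{RT}. Under geometric conditions of this kind, semilinear equations were stabilized in \cite{Zua,DLZ,JL13}. Without them, the invariance principle can still be used in the weak topology \cite{Sle,Har01}. The work closest to ours is by Joly and Laurent \cite{JL20}. They obtain convergence in norm in the presence of undamped geodesics, provided that smooth solutions of the linear equation decay fast enough. To our knowledge it has remained open whether any such condition on the linear decay is needed.

We show that one is needed. Theorem~\ref{main} gives an equation \eqref{wave} with smooth coefficients for which all hypotheses of the passivity argument hold, but the zero state is not even locally attractive. Theorem~\ref{cubic} gives non-decaying solutions for a product metric, a constant potential and $f=a(x)u^3$. In the positive direction, Theorem~\ref{pos} identifies a bound on $f$ in terms of $\gamma$ which excludes this behavior, and its exponent cannot be lowered.

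The mechanism is as follows. We use eigenfunctions with frequencies proportional to $3^j$, which are trapped in an undamped band. Their tails reach a sequence of thin layers that accumulate at the edge of the band. In the $j$-th layer the nonlinearity converts mode $j$ into its third harmonic, which is mode $j+1$. The damping of mode $j$ is much slower than this conversion, so little energy is lost. But it is much faster than the next conversion, so it removes what is left of mode $j$ and prevents the energy from flowing back. All other interactions are controlled, on the whole time axis, by the finiteness of the dissipated energy.

Chains of resonances were used to move energy to high frequencies in \cite{Bou,CKSTT}. The idea of designing a nonlinearity as a sequence of transfers with separated time scales is prominent in \cite{Tao}. G\'erard and Grellier \cite{GG} discovered that damping can promote the growth of Sobolev norms. They consider the integrable Szeg\H o equation with only the lowest mode damped, whereas here every mode is damped. We remove non-resonant terms by integration by parts in time, as in the normal form method \cite{Sha}.

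In Section~\ref{S2} we list the assumptions and state the results. Section~\ref{S3} treats the weak $\omega$-limit set and the stable case. The example is defined in Section~\ref{S4}. In Sections~\ref{S5} and \ref{S6} we derive a reduced system for its resonant modes, which is analyzed in Section~\ref{S7}.

\section{Preliminaries and Main Results}\label{S2}

We consider the following assumptions.
\begin{description}
\item[\textbf{(A1)}] $M$ is a smooth, closed, connected Riemannian manifold. The functions $V,\gamma\in C^\infty(M)$ satisfy $V>0$, $\gamma\ge0$ and $\gamma\not\equiv0$.
\item[\textbf{(A2)}] $f\in C^\infty(M\times\R)$ satisfies $f(x,0)=f_u(x,0)=0$ and $|f_u|\le\frac12\min V$.
\item[\textbf{(A3)}] For some $\alpha\in(0,1]$ and $C_\alpha>0$ there holds $|f_u(x,u)|\le C_\alpha\gamma(x)^\alpha$ on $M\times\R$.
\end{description}
We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the norm and the inner product of $L^2$ in space. The state $y=[u,v]^\top$, with $v=u_t$, lies in $\HH=H^1(M)\times L^2(M)$, and
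\[
\|y\|_\HH^2=\|\nabla u\|^2+\|\sqrt Vu\|^2+\|v\|^2 .
\]
Equation \eqref{wave} reads $y_t=\LL y+\NN y$, where
\[
\LL y=[v,\Delta u-Vu-\gamma v]^\top,\qquad \NN y=[0,-f(\cdot,u)]^\top .
\]
The operator $\LL$, defined on $H^2\times H^1$, generates a contraction semigroup and has a compact inverse. The map $\NN$ is globally Lipschitz. So every $y_0\in\HH$ yields a unique global mild solution \cite[Section~6.1]{Pazy}. With $F(x,u)=\int_0^uf(x,s)\dd s$, the energy $H(y)=\frac12\|y\|_\HH^2+\int_MF(x,u)$ satisfies
\begin{equation}\label{energy}
H(y(t))+\int_0^t\|\sqrt\gamma\,u_t\|^2\dd s=H(y_0).
\end{equation}
By (A2), $H$ is uniformly convex and $\frac14\|y\|_\HH^2\le H(y)\le\frac34\|y\|_\HH^2$. Hence zero is the only equilibrium, and it is Lyapunov stable. The linearization at zero is the equation with $f=0$.

\begin{trm}\label{pos}
Assume (A1)--(A3). Then every mild solution of \eqref{wave} tends to zero weakly in $\HH$. If (A3) holds with $\alpha=1$, in particular if $f=0$, then every mild solution tends to zero in norm.
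\end{trm}

Our main result is the following.

\begin{trm}\label{main}
For every $d\ge2$ there are a manifold $M$ of dimension $d$ and functions $V,\gamma,f$ with the following properties. Assumptions (A1) and (A2) hold, (A3) holds for every $\alpha<1$, and $f$ is real analytic in $u$. Moreover, \eqref{wave} has nonzero solutions $y_J$, with smooth initial data, such that
\begin{equation}\label{nodecay}
y_J(0)\to0\ \text{ in }C^\infty\qquad\text{and}\qquad
\frac{\lim_{t\to\infty}H(y_J(t))}{H(y_J(0))}\to1,\qquad\text{as }J\to\infty .
\end{equation}
For $d=2$ one can take $M=S^2$, with the metric arbitrarily close to the round one and $V$ arbitrarily close to $\frac14$ in $C^\infty$.
\end{trm}

\begin{trm}\label{cubic}
Let $M$ be the Riemannian product of the unit sphere $S^2$ and a circle of radius $2^{-1/10}$. There are $a,\gamma\in C^\infty(M)$, with $\gamma\ge0$ and $\gamma\not\equiv0$, such that
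\[
u_{tt}+\gamma(x)u_t-\Delta u+\tfrac14u+a(x)u^3=0
\]
has nonzero global solutions $y_J$, bounded in $\HH$, which satisfy \eqref{nodecay}.
\end{trm}

\begin{rem}
For large $J$ the solutions in Theorem~\ref{main} tend to zero weakly, while their norms stay away from zero. So their $\omega$-limit sets in $\HH$ are empty, and their norms in $H^{1+s}\times H^s$ tend to infinity for every $s>0$.
\end{rem}

\begin{rem}
The map $\NN$ is compact. If $\e^{t\LL}$ is exponentially stable, bounded trajectories are therefore precompact by Webb's theorem \cite{Webb}. For $d=1$ this is always the case \cite{RT}, so the restriction $d\ge2$ is necessary. Theorem~\ref{main} also shows that exponential stability in Webb's theorem cannot be replaced by asymptotic stability and a compact resolvent.
\end{rem}

\section{Weak $\omega$-limit Set and Asymptotic Stability for $\alpha=1$}\label{S3}

\begin{proof}[Proof of Theorem~\ref{pos}]
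We first use the invariance principle in the weak topology, cf.~\cite{Har01}.

\step{Step 1 (Weak convergence)} Let $t_n\to\infty$. By \eqref{energy} and the Arzel\`a--Ascoli theorem, a subsequence of $y(t_n+\cdot)$ converges in $C_{\rm loc}(\R;L^2\times H^{-1})$. The limit $[\bar u,\bar u_t]^\top$ is bounded in $\HH$, solves \eqref{wave}, and satisfies $\gamma\bar u_t=0$. By (A3), $f$ vanishes where $\gamma$ does. Thus $f(x,\bar u)$ does not depend on $t$.

For each $s$, the difference $\bar u(\cdot+s)-\bar u$ therefore solves $v_{tt}-\Delta v+Vv=0$ and vanishes on $\R\times\{\gamma>0\}$. Its time averages against $\e^{\ii\omega t}$ are its spectral components. They lie in eigenspaces of $-\Delta+V$ and vanish on an open set, so they are zero by elliptic unique continuation \cite{Aro}. Hence $\bar u$ is an equilibrium, that is, $\bar u=0$.

\step{Step 2 (Precompactness for $\alpha=1$)} We have $\frac{\mathrm d}{\mathrm dt}\NN y=[0,\sqrt\gamma\,h]^\top$ with $|h|\le C_1\sqrt\gamma\,|u_t|$. So $h\in L^2(\R^+;L^2)$. As in \cite{Oos}, the function $z(t)=\int_0^t\e^{(t-s)\LL}[0,\sqrt\gamma\,h]^\top\dd s$ is bounded in $\HH$, because
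\[
\tfrac12\tfrac{\mathrm d}{\mathrm dt}\|z\|_\HH^2=-\|\sqrt\gamma\,z_2\|^2+\la h,\sqrt\gamma\,z_2\ra\le\tfrac14\|h\|^2 .
\]
An integration by parts in Duhamel's formula gives
\[
y(t)=\e^{t\LL}y_0+\LL^{-1}\big(\e^{t\LL}\NN y_0-\NN y(t)+z(t)\big).
\]
Since $\LL^{-1}$ is compact, the second term has precompact range. So does the first, for $y_0\in D(\LL)$ and then by density for all $y_0$. Together with Step~1 this gives convergence in norm.
\end{proof}

\section{Construction of the Example}\label{S4}

Let $\theta$ and $\varphi$ be the polar angle and the longitude on the round unit sphere, and define $r\in\R$ by $\tanh r=\cos\theta$. Integrals in space now refer to the standard measure of $S^2$. Fix $K\in\N$ and put $\rho=2^{1/5}/K$. We study
\begin{equation}\label{model}
u_{tt}+\gamma u_t+Pu+f(x,u)=0,\qquad P=-\Delta_{S^2}-\rho\,\partial_\varphi^2+\tfrac14 ,
\end{equation}
with $\|y\|_\HH^2=\la Pu,u\ra+\|u_t\|^2$. This equation is brought into the form \eqref{wave} at the end of Section~\ref{S7}. All coefficients and solutions will be even in $\varphi$.

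\subsection*{The spectrum}
The functions that are even in $\varphi$ have the orthonormal basis $\phi_k$, $k=(\ell,m)$, $0\le m\le\ell$, where $\phi_k$ is a multiple of $P_\ell^m(\cos\theta)\cos m\varphi$. There holds
\[
P\phi_k=\omega_k^2\phi_k,\qquad\omega_k=\sqrt{(\ell+\tfrac12)^2+\rho m^2},\qquad\|\phi_k\|_{L^\infty}\le C\omega_k^{1/2},
\]
and $\phi_k$ has the parity $(-1)^{\ell-m}$ in $r$. We call $m/(\ell+\frac12)$ the \emph{slope} of $k$.

\begin{lem}\label{nonres}
Let $k_0,\dots,k_3$ be modes with frequencies at most $\Lambda$. Suppose that they do not all have the same slope, and that they do not form two pairs of equal modes. Then, for all signs,
\[
|\omega_{k_0}\pm\omega_{k_1}\pm\omega_{k_2}\pm\omega_{k_3}|\ge C^{-1}\Lambda^{-39}.
\]
\end{lem}

\begin{proof}
Replace $\rho$ by a variable $z$. The product of the eight signed sums, multiplied by $4^4$, is a polynomial $\Phi(z)$ of degree at most four. Its coefficients are integers of size $O(\Lambda^8)$.

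Suppose that $\Phi\equiv0$. By analyticity, one of the sums $\sum_\nu\pm(\ell_\nu+\frac12)\sqrt{1+zs_\nu^2}$ then vanishes identically, where $s_\nu$ are the slopes. The functions $\sqrt{1+zs^2}$ with distinct $s\ge0$ are linearly independent, as one sees from their branch points. So the terms with a common slope cancel. Thus all slopes agree, or there are two pairs of equal modes. Both cases are excluded.

Hence $\Phi\not\equiv0$, and $\Phi(\rho)\ne0$ because $\rho$ has degree five. The algebraic integer $K^4\Phi(\rho)$ has a norm of modulus at least one, and its four other conjugates are $O(\Lambda^8)$. So $|\Phi(\rho)|\ge C^{-1}\Lambda^{-32}$. Since each of the eight factors is at most $4\Lambda$ in modulus, the claim follows.
\end{proof}

The modes of slope $\frac23$ are called \emph{ray modes}. They are $k=(\frac{3p-1}2,p)$ with $p\in\N$ odd, and we index them by $p$:
\[
\phi_p=\psi_p(r)\cos p\varphi,\qquad\omega_p=p\,\omega_*,\qquad\omega_*=\sqrt{9/4+\rho}.
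\]
The function $\psi_p$ has the parity $(-1)^{(p-1)/2}$, and we take it positive for large $r$. It decays beyond the point $r_0>0$ with $\cosh r_0=\frac32$. To describe this, put
\[
q(r)=1-\tfrac94\sech^2r,\qquad S(r)=\int_{r_0}^{|r|}\sqrt{q(s)}\dd s\quad\text{for }|r|\ge r_0,
\]
and $S(r)=0$ for $|r|\le r_0$. The next lemma is proved in the Appendix.

\begin{lem}\label{tails}
There is $C_0$ such that, for $r>r_0$ and $p\min\{1,S(r)\}\ge C_0$,
\[
C^{-1}q^{-1/4}\e^{-pS}\le\psi_p\le Cq^{-1/4}\e^{-pS}.
\]
\end{lem}

\subsection*{The coefficients}
Fix a nonzero $\chi\in C_c^\infty((-1,1);[0,1])$. Fix also a smooth nondecreasing function $\Theta$ with $\Theta=0$ on $(-\infty,-2]$ and $\Theta=1$ on $[-1,\infty)$. For $j\ge j_0$ let
\[
n_j=3^j,\qquad\beta_j=\e^{-j^2},\qquad\gamma_j=\e^{-j^3},\qquad\eps_j=\gamma_j\beta_j^{-4}\e^{j^{3/2}},
\]
\[
\chi_j=\chi(n_jS-j^2),\qquad a_j=\eps_j\operatorname{sgn}(r)\,\chi_j^3\cos(6n_j\varphi).
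\]
The \emph{layers} $\supp\chi_j$ are disjoint, and $|\nabla\chi_j|\le Cn_j$. For $\kappa\in\{0,1\}$ we define
\begin{equation}\label{coeff}
\gamma=\sum_{j\ge j_0}\gamma_j\,\Theta(n_jS-j^2),\qquad
f=\sum_{j\ge j_0}f_j,\qquad f_j(x,u)=\frac{a_j(x)\,u^3}{1+\kappa\beta_j^6u^2}.
\end{equation}
Each derivative of the $j$-th terms costs at most a fixed power of $n_j$, so $\gamma$ and $f$ are smooth. The damping vanishes exactly on the band $|r|\le r_0$. Moreover $\gamma\le1$, and $\gamma\ge\gamma_j$ on the $j$-th layer.

From now on, constants $C$ and $O$-terms depend only on $\rho$, $\chi$ and $\Theta$. The integer $j_0$ is taken sufficiently large in terms of these constants. We write
\[
X\preceq_jY\qquad\text{if}\qquad X\le\e^{Cj^{3/2}}Y .
\]
This notation absorbs fixed powers of $n_j$ and of $\beta_j/\beta_{j+1}$. For instance, $\eps_j\preceq_j\gamma_j\beta_j^{-4}$.

Let $\Omega_i=\{n_iS\ge i^2-2\}$. This set supports the $i$-th terms in \eqref{coeff}. For every ray mode,
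\begin{equation}\label{sup}
\sup_{\Omega_i}|\phi_p|\le Cn_i\exp\Big(-\frac p{n_i}(i^2-2)\Big).
\end{equation}
Indeed, this follows from Lemma~\ref{tails} if $p(i^2-2)\ge C_0n_i$, and from $|\phi_p|\le C\sqrt p$ otherwise.

\subsection*{Damping rates and conversion rates}
The energy will be carried by the ray modes $n_j$. We also have to follow their neighbors, which form the \emph{clusters}
\[
\CC_j=\{p\text{ odd}:\ 0.8\,n_j<p<1.1\,n_j\}.
\]
For $p_1,p_2,p_3\in\CC_j$ with $p_1+p_2+p_3=3n_j$ let $I_j(p_1,p_2,p_3)=\int a_j\phi_{3n_j}\phi_{p_1}\phi_{p_2}\phi_{p_3}$. We set
\[
\Gamma_k=\int\gamma\phi_k^2,\qquad c_j=\frac{I_j(n_j,n_j,n_j)}{8\omega_*^3n_j^3},\qquad\delta_j=\frac{\Gamma_{n_j}}{2c_j}.
\]

\begin{lem}\label{rates}
There holds
\begin{gather}
c_j=\gamma_j\beta_j^2\,\e^{j^{3/2}+O(j)},\qquad\delta_j=\e^{-j^{3/2}+O(j)},\label{cdelta}\\
|I_j(p_1,p_2,p_3)|\le C\,I_j(n_j,n_j,n_j).\label{Ibound}
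\end{gather}
Furthermore, for $p\in\CC_j$,
\begin{equation}\label{Gamma}
\gamma_j\beta_j^{2p/n_j}\preceq_j\Gamma_p,\qquad\|\gamma\phi_p\|\preceq_j\beta_j\Gamma_p^{1/2},\qquad\Gamma_p^{1/2}\preceq_j\beta_j .
\end{equation}
\end{lem}

\begin{proof}
Let $n=n_j$. The product $\psi_{3n}\psi_n^3$ is odd in $r$, and $\int_0^{2\pi}\cos6n\varphi\,\cos3n\varphi\,\cos^3n\varphi\dd\varphi=\pi/8$. By Lemma~\ref{tails}, $I_j(n,n,n)$ is therefore positive and comparable to
\[
\eps_j\int_{r_0}^\infty\chi_j^3\,q^{-1}\e^{-6nS}\dd r=\eps_j\beta_j^6\,\e^{O(j)} .
\]
Since $p_1+p_2+p_3=3n$, a constant multiple of the same integral bounds $|I_j(p_1,p_2,p_3)|$. This proves \eqref{Ibound} and the formula for $c_j$.

Integration over the $j$-th layer gives $\Gamma_p\ge\gamma_j\beta_j^{2p/n}\e^{-Cj}$ for $p\in\CC_j$. Conversely, \eqref{sup} yields
\[
\Gamma_n\le C\sum_{i\ge j_0}n_i^2\exp\big(-i^3-2\cdot3^{j-i}(i^2-2)\big)\le\gamma_j\beta_j^2\,\e^{Cj}.
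\]
For the terms $i=j-l<j$ we have used $j^3-i^3\le3lj^2$ and $2\cdot3^l(i^2-2)\ge(3l+2)(i+l)^2$. The latter holds for all $l\ge1$ if $i$ is large. This proves the formula for $\delta_j$.

Outside the sets $\Omega_i$ with $i<j/2$ we have $\gamma\le2\e^{-j^3/8}$. On these sets, \eqref{sup} gives $|\phi_p|\preceq_j\exp(-3^{j/2})$ for $p\in\CC_j$. Together with the lower bound for $\Gamma_p$, this proves the second estimate in \eqref{Gamma}. The third follows from it, because $\Gamma_p\le\|\gamma\phi_p\|$.
\end{proof}

\section{Dissipation Estimates}\label{S5}

In this section and the next, $u$ is any solution of \eqref{model}, \eqref{coeff} that is even in $\varphi$ and has $\|y(0)\|_\HH\le\frac12$. For both values of $\kappa$, the map $u\mapsto f(\cdot,u)$ is Lipschitz from bounded sets of $H^1(S^2)$ to $L^2$, and
\begin{equation}\label{Hnorm}
\big|H(y)-\tfrac12\|y\|_\HH^2\big|\le C\eps_{j_0}\|y\|_\HH^4 .
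\end{equation}
By \eqref{energy} and continuity, the solution is thus global, with
\[
\|y(t)\|_\HH\le2\|y(0)\|_\HH\le1,\qquad\int_0^\infty\|\sqrt\gamma\,u_t\|^2\dd t\le1 .
\]
We put $G=\gamma u_t+f(\cdot,u)$ and introduce the amplitudes $A_k=\e^{\ii\omega_kt}\big(\omega_k\la u,\phi_k\ra+\ii\la u_t,\phi_k\ra\big)$. They satisfy $\sum_k|A_k|^2=\|y\|_\HH^2$ and
\begin{equation}\label{ampl}
\dot A_k=-\ii\,\e^{\ii\omega_kt}\la G,\phi_k\ra,\qquad
u=\sum_k\frac{A_k\e^{-\ii\omega_kt}+\overline{A_k}\,\e^{\ii\omega_kt}}{2\omega_k}\,\phi_k .
\end{equation}
For a weight $w=w(r)$ with values in $[0,1]$ let $D_w^2=\sum_k\|w\phi_k\|^2|A_k|^2$. Norms in time are taken over $\R^+$, unless an interval is indicated.

\begin{lem}\label{diss}
Let $\Pi$ be the orthogonal projection onto a set of modes with frequencies at least $\lambda\ge\frac12$. Then, for $i\ge j_0$ and $2\le b\le6$,
\begin{gather}
\|G\|_{L^2(\R^+;L^2)}+\|D_{\sqrt\gamma}\|_{L^2}\le C,\qquad\|D_{\chi_i}\|_{L^2}\le C\gamma_i^{-1/2},\label{diss1}\\
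\int_0^\infty\|\chi_i\Pi u\|_{L^b}^b\dd t\le Cn_i^{b-2}\lambda^{-2}\gamma_i^{-1}.\label{diss2}
\end{gather}
\end{lem}

\begin{proof}
We use Ingham's inequalities \cite{Ing}. If real numbers $\lambda_k$ have mutual distances at least $g>0$, and $I$ is an interval of length $T_*>2\pi/g$, then $\int_I|\sum z_k\e^{\ii\lambda_kt}|^2\dd t$ is comparable to $\sum|z_k|^2$. The constants depend only on $g$ and $T_*$. For each fixed $m$, the numbers $\pm\omega_{(\ell,m)}$ satisfy the hypothesis with $g=(1+\rho)^{-1/2}$.

Fix such an interval $I$ and $t\in I$. Let $v$ solve $v_{tt}+Pv=0$ with the constant amplitudes $A_k(t)$. We apply Ingham's inequalities for each $m$ and each $r$, and integrate against $w^2$. This gives
\[
D_w(t)^2\le C\int_I\|wv_t\|^2\dd s,\qquad\lambda^2\int_I\|w\Pi v\|^2\dd s\le CD_w(t)^2 .
\]
By \eqref{ampl}, $\|u_t-v_t\|+\lambda\|\Pi(u-v)\|\le C\|G\|_{L^2(I;L^2)}$ on $I$. Summing over consecutive intervals, we find for every multiple $T$ of $T_*$
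\begin{equation}\label{obs}
\int_0^T\big(D_w^2+\lambda^2\|w\Pi u\|^2\big)\dd t\le C\int_0^T\big(\|wu_t\|^2+\|G\|^2\big)\dd t .
\end{equation}
The integral of $\|wu_t\|^2$ is at most $1$ for $w=\sqrt\gamma$, and at most $\gamma_i^{-1}$ for $w=\chi_i$.

In two dimensions we have the Gagliardo--Nirenberg inequality $\|z\|_{L^b}^b\le C\|z\|^2\|z\|_{H^1}^{b-2}$, and $\|\chi_i\Pi u\|_{H^1}\le Cn_i$. With $b=6$ and $\Pi$ the identity, \eqref{obs} yields
\[
\int_0^T\|G\|^2\dd t\le2+C\sum_{i\ge j_0}\eps_i^2n_i^4\Big(\gamma_i^{-1}+\int_0^T\|G\|^2\dd t\Big).
\]
For large $j_0$ the last term can be absorbed, which bounds $G$. The other estimates now follow from \eqref{obs} and the Gagliardo--Nirenberg inequality.
\end{proof}

\section{The Reduced System}\label{S6}

For a ray mode $p$, the contribution of the $i$-th layer to $\ii\dot A_p$ is
\[
N_p^i(t)=\e^{\ii\omega_pt}\la f_i(\cdot,u),\phi_p\ra .
\]
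We also admit negative odd indices, by setting $A_{-p}=\overline{A_p}$ and $\phi_{-p}=\phi_p$. For odd integers with $p_1+p_2+p_3=p$ we define the \emph{resonant term}
\[
Z_p^i(p_1,p_2,p_3)=\frac{\int a_i\phi_p\phi_{p_1}\phi_{p_2}\phi_{p_3}}{8\omega_*^3|p_1p_2p_3|}\,A_{p_1}A_{p_2}A_{p_3}.
\]
It is symmetric in $p_1,p_2,p_3$.

\begin{lem}\label{normal}
Let $0<p\le5n_i$ be odd. Then
\begin{equation}\label{NF}
N_p^i=\sum_{\substack{p_1+p_2+p_3=p\\|p_1|,|p_2|,|p_3|\le5n_i}}Z_p^i(p_1,p_2,p_3)+\dot\eta+h,
\end{equation}
with $\|\eta\|_{L^\infty}+\|\eta\|_{L^2}+\|h\|_{L^1}\preceq_i\beta_i$. Each term $Z$ of the sum satisfies
\begin{align}
\|Z\|_{L^1}&\preceq_i\beta_i^{(p+|p_3|)/n_i-4},\label{Z1}\\
\|Z\|_{L^2}&\preceq_i\gamma_i^{1/2}\beta_i^{(p+|p_2|+|p_3|)/n_i-4}.\label{Z2}
\end{align}
It vanishes unless one of $p,|p_1|,|p_2|,|p_3|$ equals $3n_i$.
\end{lem}

\begin{proof}
Let $\Lambda=\beta_i^{-5}$, and split $u=u_\le+u_>$ at the frequency $\Lambda$.

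\step{Step 1 (Truncation)} There holds
\[
|f_i(x,u)-a_iu_\le^3|\le\eps_i\beta_i^6\chi_i^3|u|^5+2\eps_i\chi_i^3|u_>|(u^2+u_\le^2).
\]
For the first term, H\"older's inequality, the Gagliardo--Nirenberg inequality and $\|u\|_{H^1}\le C$ would lose a power of $\|\chi_iu\|$, so we enlarge the cut-off. Choose $\tilde\chi\in C_c^\infty((-1,1);[0,1])$ equal to one on $\supp\chi$, and put $\tilde\chi_i=\tilde\chi(n_iS-i^2)$. By \eqref{obs} and \eqref{diss1}, estimate \eqref{diss2} holds for $\tilde\chi_i$ as well. Since $\chi_i^3\le\tilde\chi_i^5$, the space-time integral of the first term is $\preceq_i\eps_i\beta_i^6\gamma_i^{-1}\preceq_i\beta_i^2$.

For the second term we use the Cauchy--Schwarz inequality and \eqref{diss2}, with $b=2$, $\lambda=\Lambda$ and with $b=4$, $\lambda=\frac12$. Its integral is $\preceq_i\eps_i\Lambda^{-1}\gamma_i^{-1}\preceq_i\beta_i$. As $|\phi_p|\preceq_i1$, both errors can be put into $h$.

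\step{Step 2 (Non-resonant terms)} We expand $\e^{\ii\omega_pt}\la a_iu_\le^3,\phi_p\ra$ by \eqref{ampl}. This gives $O(\Lambda^6)$ terms
\[
\frac{\int a_i\phi_p\phi_{k_1}\phi_{k_2}\phi_{k_3}}{8\omega_{k_1}\omega_{k_2}\omega_{k_3}}\,A_{k_1}^\pm A_{k_2}^\pm A_{k_3}^\pm\,\e^{\ii\sigma t}=:W(t)\,\e^{\ii\sigma t},
\]
where $A^+=A$, $A^-=\overline A$ and $\sigma=\omega_p\mp\omega_{k_1}\mp\omega_{k_2}\mp\omega_{k_3}$. If the four modes form two equal pairs, then $W=0$, because $a_i$ is odd in $r$. If all four are ray modes, then $\sigma\in\omega_*\mathbb Z$, and the terms with $\sigma=0$ are the resonant terms. By Lemma~\ref{nonres}, all remaining terms have $|\sigma|\ge C^{-1}\Lambda^{-39}$. For these we write
\[
W\e^{\ii\sigma t}=\frac{\mathrm d}{\mathrm dt}\Big(\frac{W\e^{\ii\sigma t}}{\ii\sigma}\Big)-\frac{\dot W\e^{\ii\sigma t}}{\ii\sigma}.
\]
We have $\|\chi_i\phi_k\|\,|A_k|\le D_{\chi_i}\le1$ and $|\dot A_k|\le\|G\|$. Applying the first bound to an undifferentiated factor, we get $|W|\le\eps_i\Lambda^CD_{\chi_i}$ and $|\dot W|\le\eps_i\Lambda^CD_{\chi_i}\|G\|$. By \eqref{diss1}, the total contribution to the norms of $\eta$ and $h$ is at most
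\[
\eps_i\Lambda^C\gamma_i^{-1/2}=\e^{-i^3/2+O(i^2)}\le\beta_i .
\]

\step{Step 3 (Resonant terms)} Let $b_p=\sup_{\Omega_i}|\phi_p|$. Then
\[
|Z|\le C\eps_i\,b_pb_{p_3}D_{\chi_i}^2,\qquad|Z|\le C\eps_i\,b_pb_{p_2}b_{p_3}D_{\chi_i}.
\]
Now \eqref{sup} and \eqref{diss1} give \eqref{Z1} and \eqref{Z2}. There are $O(L)$ resonant terms with $\max|p_\nu|=L$. By the first bound, those with $L>5n_i$ have total $L^1$-norm
\[
\preceq_i\beta_i^{-4}\sum_{L>5n_i}L\,\e^{-L(i^2-2)/n_i}\preceq_i\beta_i .
\]
So they can be put into $h$.

Finally, let $Z\not\equiv0$ and put $p_0=-p$, so that $p_0+\dots+p_3=0$. The integration in $\varphi$ requires $\sum\pm p_\nu=6n_i$ for some choice of signs. Hence the four indices split into two groups, with sums $3n_i$ and $-3n_i$. Since $3n_i$ and all $p_\nu$ are odd, one of the groups consists of a single index.
\end{proof}

Two families of resonant terms remain significant. With all summation indices in $\CC_j$, they are
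\begin{align*}
Q_j&=\sum_{p_1+p_2+p_3=3n_j}\frac{I_j(p_1,p_2,p_3)}{8\omega_*^3\,p_1p_2p_3}\,A_{p_1}A_{p_2}A_{p_3},\\
R_p&=A_{n_{j+1}}\sum_{p_1+p_2=3n_j-p}\frac{I_j(p,p_1,p_2)}{8\omega_*^3\,n_jp_1p_2}\,\overline{A_{p_1}A_{p_2}},\qquad p\in\CC_j .
\end{align*}
The term $Q_j$ drives the mode $n_{j+1}$, and $R_p$ is the reaction on the cluster $\CC_j$. We put $Q_{j_0-1}=0$. By \eqref{Ibound} all coefficients are at most $Cc_j$ in modulus, and those with all indices equal to $n_j$ are exactly $c_j$. In particular,
\begin{equation}\label{crude}
|Q_j|+|R_p|\preceq_jc_j,\qquad p\in\CC_j .
\end{equation}

On an interval $I$ with left endpoint $t_0$ we use the notation
\[
\|z\|_{p,I}=\|z\|_{L^\infty(I)}+\Gamma_p^{1/2}\|z\|_{L^2(I)},\qquad
(\mathcal T_pg)(t)=\int_{t_0}^t\e^{-\Gamma_p(t-s)/2}g(s)\dd s .
\]
Since $\Gamma_p\le1$, Young's inequality and an integration by parts give
\begin{equation}\label{young}
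\|\mathcal T_p(\dot\eta+h+g)\|_{p,I}\le C\big(\|\eta\|_{L^\infty(I)}+\|\eta\|_{L^2(I)}+\|h\|_{L^1(I)}+\Gamma_p^{-1/2}\|g\|_{L^2(I)}\big).
\end{equation}

\begin{prop}\label{reduced}
Let $j\ge j_0$, $p\in\CC_j$ and $t_0\ge0$. Then, on $I=[t_0,\infty)$,
\begin{equation}\label{red}
A_p=\e^{-\Gamma_p(t-t_0)/2}A_p(t_0)-\ii\,\mathcal T_p\big(R_p+\mathbf 1_{\{p=n_j\}}Q_{j-1}\big)+E_p,
\qquad\|E_p\|_{p,I}\preceq_j\beta_j^{1/10}.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{ampl}, $\dot A_p=-\ii\e^{\ii\omega_pt}\la\gamma u_t,\phi_p\ra-\ii\sum_iN_p^i$, and the series converges uniformly. We call a term \emph{negligible} if it has the form $\dot\eta+h+g$, with the right hand side of \eqref{young} being $\preceq_j\beta_j^{1/10}$.

\step{Step 1 (Damping)} Let $\gamma_{kp}=\la\gamma\phi_k,\phi_p\ra$. Since $\gamma$ does not depend on $\varphi$, this vanishes unless $k=(\ell,p)$ for some $\ell$. The damping term equals
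\[
-\tfrac12\Gamma_pA_p-\tfrac12\sum_{\phi_k\ne\phi_p}\gamma_{kp}A_k\e^{\ii(\omega_p-\omega_k)t}+\tfrac12\sum_k\gamma_{kp}\overline{A_k}\,\e^{\ii(\omega_p+\omega_k)t}.
\]
The frequencies $\sigma$ in the two sums are uniformly separated from each other and from zero, so $\sum\sigma^{-2}\le C$. We integrate by parts as in Lemma~\ref{normal}, using $|\gamma_{kp}|\le\Gamma_k^{1/2}\Gamma_p^{1/2}$ and $\sum_k\gamma_{kp}^2=\|\gamma\phi_p\|^2$. The two sums become $\dot\eta+g$, with
\[
|\eta|\le C\Gamma_p^{1/2}D_{\sqrt\gamma},\qquad|g|\le C\|\gamma\phi_p\|\,\|G\| .
\]
By \eqref{Gamma} and \eqref{diss1} they are negligible.

\step{Step 2 (Layers $i\le j-2$)} From \eqref{sup} and \eqref{diss2} with $b=3$ we obtain
\[
\|N_p^i\|_{L^1}\le\exp\big(5i^2-0.8\cdot3^{j-i}(i^2-2)\big)\le\exp(-3^{j-2-i}i^2)\le\beta_{j-2}.
\]
So the sum of these terms is negligible.

For $i\ge j-1$ we have $p\le5n_i$, and Lemma~\ref{normal} applies. The sum over these $i$ of the remainders in \eqref{NF} is negligible. It remains to examine the nonzero resonant terms, of which there are $O(n_i^2)$ in the $i$-th layer.

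\step{Step 3 (Layer $j-1$)} Here $p>2.4\,n_{j-1}$. If $p\ne n_j$, we may assume $|p_3|=3n_{j-1}$. Then \eqref{Z1} gives $\|Z\|_{L^1}\preceq_j\beta_j^{1.4}$.

If $p=n_j$, the terms with some $|p_\nu|\ge1.1\,n_{j-1}$ are negligible by \eqref{Z1}. In the other terms, three indices below $1.1\,n_{j-1}$ add up to $3n_{j-1}$. So all three lie in $\CC_{j-1}$, and these terms sum to $Q_{j-1}$.

\step{Step 4 (Layer $j$)} We order the indices so that $|p_3|=3n_j$ and $|p_1|\le|p_2|$. If $|p_2|\ge1.1\,n_j$, then \eqref{Z2} and \eqref{Gamma} give
\[
\|Z\|_{L^2}\preceq_j\gamma_j^{1/2}\beta_j^{p/n_j+1/10}\preceq_j\Gamma_p^{1/2}\beta_j^{1/10},
\]
which is negligible. Otherwise, the relation $p_1+p_2+p_3=p$ forces $p_3=3n_j$ and $-p_1,-p_2\in\CC_j$. The index $3n_j$ can occupy three positions, so these terms sum to $R_p$.

\step{Step 5 (Layers $i\ge j+1$)} Again let $|p_3|=3n_i$ and $|p_1|\le|p_2|$. Then $p+|p_1|+|p_2|\ge3n_i$, and hence $p+|p_2|\ge1.5\,n_i$. By \eqref{Z2}, $\|Z\|_{L^2}\preceq_i(\gamma_i\beta_i)^{1/2}$. Since $\gamma_{j+1}\le\gamma_j\beta_j^3$, the sum of all these norms is $\preceq_j\gamma_j^{1/2}\beta_j^2\preceq_j\Gamma_p^{1/2}\beta_j^{9/10}$. This is negligible as well, and \eqref{red} follows from \eqref{young}.
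\end{proof}

\section{Loss of Asymptotic Stability}\label{S7}

For $J\ge j_0$ let $y_J$ be the solution of \eqref{model}, \eqref{coeff} with
\begin{equation}\label{data}
u(0)=\frac{\mu_J}{\omega_{n_J}}\,\phi_{n_J},\qquad u_t(0)=0,\qquad\mu_J=\e^{-J^{5/4}}.
\end{equation}
Thus $A_{n_J}(0)=\mu_J$, and all other amplitudes vanish initially. We define
\[
T_j=0\quad\text{for }j<J,\qquad T_j=c_j^{-1}\delta_j^{-2}\quad\text{for }j\ge J,
\]
and $\mu_j=|A_{n_j}(T_{j-1})|$ for $j\ge J$. By \eqref{cdelta}, the times $T_j$ are nondecreasing and tend to infinity, and
\begin{equation}\label{scales}
c_jT_j\preceq_j1,\qquad c_jT_{j-1}+c_{j+1}T_j+\Gamma_{n_{j+1}}T_j\preceq_j\beta_j^3 .
\end{equation}
We say that \emph{stage $j$ is closed} if $\|Q_j\|_{L^1(T_j,\infty)}\le\beta_{j+1}^{1/10}$. Stage $j_0-1$ is closed by definition. The first lemma shows that a cluster which has been emptied stays almost empty.

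\begin{lem}\label{close}
Let $j\ge j_0$. Suppose that stage $j-1$ is closed and that
\begin{equation}\label{empty}
\max_{p\in\CC_j}|A_p(T_j)|\le\beta_j^{1/20}.
\end{equation}
Then stage $j$ is closed.
\end{lem}

\begin{proof}
For $I=[T_j,t]$ let $U(t)=\max_{p\in\CC_j}\|A_p\|_{p,I}$. If three elements of $\CC_j$ add up to $3n_j$, then the two smallest, $p'$ and $p''$, satisfy $p'+p''\le2n_j$. By \eqref{cdelta} and \eqref{Gamma},
\begin{equation}\label{two}
c_j\preceq_j\gamma_j\beta_j^2\preceq_j(\Gamma_{p'}\Gamma_{p''})^{1/2}.
\end{equation}
Consider a term of $R_p$. It is bounded by $Cc_j|A_{p_1}A_{p_2}|$. If $p$ is the largest of $p,p_1,p_2$, then \eqref{two} shows that its norm in $L^1(I)$ is $\preceq_jU^2$. Otherwise we estimate the amplitude with the largest index in $L^\infty$, and the norm in $L^2(I)$ is $\preceq_j\Gamma_p^{1/2}U^2$. Hence \eqref{red} with $t_0=T_j$ and \eqref{young} give
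\[
U(t)\preceq_j\beta_j^{1/20}+U(t)^2 .
\]
The function $U$ is continuous, and $U(T_j)\le\beta_j^{1/20}$. For large $j_0$ it follows that $U(t)\preceq_j\beta_j^{1/20}$ for all $t\ge T_j$. Using \eqref{two} once more, we find $\|Q_j\|_{L^1(T_j,\infty)}\preceq_j\beta_j^{3/20}$. For large $j_0$ this implies the claim.
\end{proof}

The second lemma describes the transfer from the mode $n_j$ to the mode $n_{j+1}$.

\begin{lem}\label{transfer}
Let $j\ge J$. Suppose that stage $j-1$ is closed and that $\mu_j^2\ge\delta_j$. Then \eqref{empty} holds, and $\mu_{j+1}^2\ge\mu_j^2-C\delta_j$.
\end{lem}

\begin{proof}
We omit the index $j$ from $n,\mu,\delta,c,\beta$. On $[T_{j-1},T_j]$ we use the time $\tau=c(t-T_{j-1})$. Its final value $\tau_*$ lies in $[\frac12\delta^{-2},\delta^{-2}]$.

\step{Step 1 (The two-mode system)} Let
\begin{equation}\label{ode}
X'=-X^2Y-\delta X,\qquad Y'=X^3,\qquad X(0)=\mu,\quad Y(0)=0 .
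\end{equation}
Then $X>0$, $Y$ is increasing, $X\le\e^{-\delta\tau}$, and $(X^2+Y^2)'=-2\delta X^2$. In particular $X,Y\le\mu\le1$. Moreover,
\[
Y\le(1/X)'=Y+\delta/X\le\mu+\mu^2/X .
\]
The upper bound gives $X\ge\mu/(2\e)$ for $\tau\le\mu^{-2}$. Hence $Y\ge\mu/(2\e)^3$ for $\tau\ge\mu^{-2}$, and the lower bound now yields $X\le C\mu/(1+\mu^2\tau)$. Consequently $\int_0^\infty X^2\dd\tau\le C$, and
\begin{equation}\label{odebounds}
\int_0^{\tau_*}\mu X\dd\tau\le Cj^{3/2},\qquad X(\tau_*)\le\e^{-1/(2\delta)}\le\beta,\qquad Y(\tau_*)^2\ge\mu^2-C\delta .
\end{equation}

\step{Step 2 (Early times)} Let $p\in\CC_j\setminus\{n\}$. Since $A_p(0)=0$, we obtain from \eqref{red} with $t_0=0$, \eqref{crude} and \eqref{scales} that
\begin{equation}\label{early}
|A_p(T_{j-1})|\preceq_j\beta^{1/10}.
\end{equation}
Next we apply \eqref{red} to $3n\in\CC_{j+1}$, again with $t_0=0$. By \eqref{crude} and \eqref{scales}, the term $R_{3n}$ and the exponential factor in $\mathcal T_{3n}$ may be dropped up to the time $T_j$. So may the integral of $Q_j$ over $[0,T_{j-1}]$. Thus
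\begin{equation}\label{target}
\Big|\ii A_{3n}(t)-\int_{T_{j-1}}^tQ_j\dd s\Big|\preceq_j\beta^{1/10},\qquad T_{j-1}\le t\le T_j .
\end{equation}

\step{Step 3 (Comparison)} Write $A_n(T_{j-1})=\mu\zeta$ with $|\zeta|=1$, and let
\[
d(\tau)=\max\Big\{|A_n-\zeta X|,\ |\ii A_{3n}-\zeta^3Y|,\ \max_{p\in\CC_j\setminus\{n\}}|A_p|\Big\}\le2 .
\]
At the reference values $A_n=\zeta X$, $\ii A_{3n}=\zeta^3Y$ and $A_p=0$ for $p\in\CC_j\setminus\{n\}$, we have
\[
Q_j=c\,\zeta^3X^3,\qquad\ii R_n=c\,\zeta X^2Y,\qquad R_p=0\quad(p\ne n).
\]
Since $\Gamma_n=2c\delta$, these are the terms of \eqref{ode}.

We expand $Q_j$ and $R_p$ around the reference values. The linear parts of $Q_j$ and $R_n$ involve only the deviations of $A_n$ and $A_{3n}$. For $p\ne n$, the linear part of $R_p$ involves only $A_{2n-p}$. In each case the coefficient is at most $Cc(X^2+XY)\le Cc\mu X$. The terms of higher order are bounded by $Ccn^2d^2$.

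We now use \eqref{red} with $t_0=T_{j-1}$, together with \eqref{early}, \eqref{target} and the fact that stage $j-1$ is closed. Subtracting the integral form of \eqref{ode} gives
\[
d(\tau)\le\e^{Cj^{3/2}}\beta^{1/10}+C\int_0^\tau\big(\mu X+n^2d\big)\,d\dd\tau' .
\]
As long as $d\le\delta^2n^{-2}$, Gronwall's lemma and \eqref{odebounds} imply $d\preceq_j\beta^{1/10}$. For large $j_0$ this bound is smaller than $\delta^2n^{-2}$. By continuity it holds on all of $[0,\tau_*]$. Both assertions now follow from \eqref{odebounds}.
\end{proof}

\begin{prop}\label{cascade}
For $\kappa\in\{0,1\}$, the solutions $y_J$ of \eqref{model}, \eqref{coeff}, \eqref{data} satisfy \eqref{nodecay}.
\end{prop}

\begin{proof}
Each $C^s$-norm of the data is at most $\mu_J$ times a power of $3^J$, so the data tend to zero in $C^\infty$. By \eqref{cdelta}, $\sum_{j\ge J}\delta_j=o(\mu_J^2)$. Let $J$ be large.

For $j_0\le j<J$ we have $T_j=0$, and \eqref{empty} is trivial. By Lemma~\ref{close} and induction, all these stages are closed. From $j=J$ on we apply Lemmas~\ref{transfer} and \ref{close} alternately. This gives, for every $j\ge J$,
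\[
\|y_J(T_j)\|_\HH^2\ge\mu_{j+1}^2\ge\mu_J^2-C\sum_{i\ge J}\delta_i=(1-o(1))\,\mu_J^2 .
\]
In particular, the hypothesis $\mu_{j+1}^2\ge\delta_{j+1}$ of the next step holds. Since $T_j\to\infty$ and $H$ is non-increasing, the claim follows from \eqref{Hnorm} and $\|y_J(t)\|_\HH\le2\mu_J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cubic}]
Take $K=1$ and $\kappa=0$, so that $f=au^3$ with $a=\sum_ja_j$. Let $s$ be the angle on the circle of radius $\rho^{-1/2}=2^{-1/10}$. The Laplacian of the product is $\Delta_{S^2}+\rho\,\partial_s^2$. We replace $\varphi$ by $\varphi+s$ in $u$ and in $a$. This turns \eqref{model} into the stated equation and multiplies all energies by the same constant. Now Proposition~\ref{cascade} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\kappa=1$. We equip $S^2$ with the smooth metric whose inverse is the inverse round metric plus $\rho\,\partial_\varphi\otimes\partial_\varphi$, and denote its Laplacian by $\Delta$. Its volume element is $w^{-2}$ times the standard one, where $w=(1+\rho\sin^2\theta)^{1/4}$. Therefore
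\[
wPw^{-1}=-\Delta+V,\qquad V=\tfrac14+w^{-1}\Delta w .
\]
As $K\to\infty$, the metric tends to the round one and $V$ tends to $\frac14$ in $C^\infty$. We fix $K$ so large that $V\ge\frac18$, and then choose $j_0$.

The function $wu$ solves \eqref{wave} with the nonlinearity $\tilde f(x,v)=wf(x,v/w)$, and it has the same energy as $u$. The function $\tilde f$ is smooth, analytic in $v$, and vanishes to third order at $v=0$. It is zero outside the layers. On the $j$-th layer,
\[
|\tilde f_v|\le2\eps_j\beta_j^{-6}\le\e^{-j^3+11j^2},\qquad\gamma\ge\e^{-j^3}.
\]
This gives (A2) for large $j_0$, and (A3) for every $\alpha<1$. Proposition~\ref{cascade} completes the proof for $d=2$. For $d>2$ we take the product with a flat torus, with coefficients and solutions that are constant along the torus.
\end{proof}

\section{Conclusions}

For a nonlinear distributed plant, a lossless structure, a uniformly convex storage functional, a strictly passive linear feedback and an asymptotically stable linearization do not imply asymptotic stability. This remains so for small smooth data, and even if the nonlinearity acts only where the damping does. The precompactness of trajectories, which is proved in \cite{MSAK} by estimates specific to the beam, can thus really fail. An extension of passivity-based design to nonlinear PDEs has to compare the strength of the damping with that of the nonlinearity. On the scale of the conditions (A3), the threshold is $\alpha=1$.

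The geometry and the coefficients of our example are constructed for the purpose, and the coefficient of the cubic term changes sign. We do not know whether energy can be retained for the nonlinearity $f=u^3$. Our results also leave open the case of nonlinear beams with a tip mass, where the linear damping rates decrease only polynomially with the frequency.

\appendix
\section{The Functions $\psi_p$}

\begin{proof}[Proof of Lemma~\ref{tails}]
There holds $\Delta_{S^2}=\cosh^2r\,(\partial_r^2+\partial_\varphi^2)$ and $\ell(\ell+1)=\frac94p^2-\frac14$. Hence
\[
\psi_p''=\big(p^2q+\tfrac14\sech^2r\big)\psi_p .
\]
By the Liouville--Green theorem with error bound \cite[Chapter~6, Theorem~2.1]{Olv}, this equation has a solution $q^{-1/4}\e^{-pS}(1+\epsilon_p)$ on $(r_0,\infty)$, where $|\epsilon_p|\le\e^{\mathcal V/2}-1$ and
\[
\mathcal V(r)=\frac1p\int_r^\infty\Big|q^{-1/4}\big(q^{-1/4}\big)''-\tfrac14q^{-1/2}\sech^2s\Big|\dd s .
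\]
The integrand decays exponentially at infinity and is $O((s-r_0)^{-5/2})$ near $r_0$. There, $S$ is comparable to $(r-r_0)^{3/2}$. So $\mathcal V\le C/(p\min\{1,S\})$, and $|\epsilon_p|\le\frac12$ in the stated range if $C_0$ is large.

The solution that decays at infinity is unique up to a factor. Thus $\psi_p=B_p\,q^{-1/4}\e^{-pS}(1+\epsilon_p)$ with $B_p>0$, and it suffices to show that $B_p$ has a positive limit. The substitution $\xi=\sqrt q/\tanh r$ gives
\[
S=\operatorname{artanh}\xi-\tfrac32\operatorname{artanh}\tfrac{2\xi}3,\qquad\lim_{r\to\infty}\e^{r-S(r)}=\tfrac12\,5^{5/4}.
\]
On the other hand,
\[
\psi_p=\Big(\frac{2\ell+1}{2\pi}\frac{(\ell-p)!}{(\ell+p)!}\Big)^{1/2}P_\ell^p(\cos\theta),\qquad
P_\ell^p(\cos\theta)\sim\frac{(\ell+p)!}{2^pp!\,(\ell-p)!}\sin^p\theta\quad\text{as }\theta\to0 .
\]
Since $\sin\theta=\sech r$ and $2\ell+1=3p$, we obtain
\[
\lim_{r\to\infty}\e^{pr}\psi_p(r)=\frac1{p!}\Big(\frac{3p}{2\pi}\frac{(\ell+p)!}{(\ell-p)!}\Big)^{1/2}\sim\frac{\sqrt3}{2\pi}\Big(\frac{5^{5/4}}2\Big)^p\qquad\text{as }p\to\infty,
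\]
by Stirling's formula. Hence $B_p\to\sqrt3/(2\pi)$.
\end{proof}

\end{document}
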